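# Spectral theory for Maxwell's equations in a magnetized cold plasma: limiting absorption, limiting amplitude and resonant heating in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full Maxwell system in $\mathbb R^3$ in the presence of an inhomogeneous magnetized cold plasma. On whole frequency bands, the permittivity tensor is indefinite in part of the plasma and the harmonic problem changes type. We prove the limiting absorption and limiting amplitude principles inside these bands, under an escape condition on the rays. For a uniform magnetic field and a density which decreases along the half-lines issued from a point, this condition holds at all but finitely many frequencies, for any number of species and without smallness or symmetry. We show that the power dissipated by collisions has a limit when the collisions vanish. This limit is the rate at which energy accumulates in the collisionless plasma, and it is non-zero for generic sources exactly on the resonant bands. A toroidal example shows that some geometric hypothesis is necessary.

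## 1. Introduction

The cold plasma model is the basic description of radio waves in the ionosphere and in fusion devices [26]. Its permittivity is a Hermitian tensor which depends on the position and on the frequency. Where the associated real quadratic form ceases to be definite, the harmonic Maxwell equations lose ellipticity and their solutions are expected to be singular. These are the plasma and *hybrid resonances*. Physicists select a solution by adding a small collision frequency $\nu$, and predict that the dissipated power survives the limit $\nu\to0$. This raises three questions. Does the limit exist (*limiting absorption*)? Is it the regime reached at large times under harmonic forcing (*limiting amplitude*)? Is the plasma actually heated?

The difficulty of the multidimensional problem has been known since Piliya and Fedorov [23], Weitzner [27], and Morawetz, Stevens and Weitzner [18]. For coefficients depending on one variable, the vanishing collision limit was established by Després, Imbert-Gérard and Weder [10]; see also [9] and, for large times, [11]. Two-dimensional scalar models whose principal part vanishes on a curve were studied in [21, 6], and Kachanovska and Peillon [17] proved limiting absorption for such a model. Hyperbolic media without change of type are treated in [5, 16]. To our knowledge, the three questions have remained open for a magnetized plasma varying in all three directions, where elliptic and hyperbolic regions coexist.

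Our starting point is the work of Cassier, Hazard and Joly [3, 4] on a plane interface between the vacuum and a Drude material. They keep the induced currents as unknowns, which makes the dispersive system selfadjoint. Following Eidus [13], they then derive both principles from the Hölder continuity of a spectral density. At the plasmonic frequency, which waves approach as their wavenumber tends to infinity, weights are not enough, and they recover this continuity by requiring *derivatives* of the source [4, §5]. In an inhomogeneous plasma, every frequency of the resonant bands is a threshold of this kind. We show that the same remedy works, at the cost of slightly more than half a derivative.

Since variables no longer separate, we estimate the density by Mourre's method [19, 20, 22, 15], whose extension to dissipative operators is found in [25]. The use of escape functions of degree one for waves governed by a symbol of degree zero is due to Colin de Verdière and Saint-Raymond [8, 7]; see also [12]. Those works concern scalar operators on closed manifolds. Here the slow electrostatic waves are coupled to a radiating field, and an escape function has to be found. The one we use is a Fourier dual of the one introduced for potentials of degree zero in [1].

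We work in the whole space, and we do not treat walls or cyclotron resonance layers. A discrete set of possible embedded eigenvalues must be excluded. In our main example, we show that there are none above the cyclotron frequencies.

Section 2 presents the model and the results. Section 3 contains the estimates of the spectral density, from which the two principles are deduced in §4. Heating is studied in §5, and §6 is devoted to the toroidal counterexample.

## 2. Mathematical model and main results

### 2.1. Mathematical model

We set the speed of light to one and consider $N$ species. The species $\alpha$ has a plasma frequency $\Omega_\alpha\in C_c^\infty(\mathbb R^3)$, $\Omega_\alpha\ge0$, and a cyclotron vector $b_\alpha(x)$, which is a constant multiple of the background magnetic field. This field is smooth, and constant outside a compact set. We fix $\rho_0$ such that all $\Omega_\alpha$ and $\nabla b_\alpha$ are supported in $\{|x|<\rho_0\}$. Without sources, the equations are
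$$
\partial_tE=\operatorname{curl}H-\sum_\alpha\Omega_\alpha J_\alpha,\qquad
\partial_tH=-\operatorname{curl}E,\qquad
\partial_tJ_\alpha=\Omega_\alpha E-b_\alpha\times J_\alpha-\nu J_\alpha .
$$
The physical currents are the $\Omega_\alpha J_\alpha$.

Let $U=(E,H,J)\in\mathcal H:=L^2(\mathbb R^3;\mathbb C^{6+3N})$, with inner product linear in the first argument, and let $\Pi U:=(0,0,J)$. We call $(E,H)$ the *field part* of $U$. The system reads $U'+i\mathbb AU+\nu\Pi U=0$, where $\mathbb A=\mathbb A_0+\mathbb B$ and
$$
\mathbb A_0U=(i\operatorname{curl}H,\,-i\operatorname{curl}E,\,0),\qquad
\mathbb BU=(WJ,\,0,\,W^*E+KJ),
$$
$$
WJ=-i\sum_\alpha\Omega_\alpha J_\alpha,\qquad (KJ)_\alpha=K_\alpha J_\alpha=-i\,b_\alpha\times J_\alpha .
$$
The operator $\mathbb A$ is selfadjoint on $H(\operatorname{curl})^2\times L^2$. We write $\sigma_{\rm pt}$ for its set of eigenvalues and $\mathcal H_{\rm ac}$ for its absolutely continuous subspace.

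Let $\sigma_{\rm cyc}$ be the compact set of all values $|b_\alpha(x)|$. For $\omega>0$ outside $\sigma_{\rm cyc}$, eliminating $J$ gives the permittivity
$$
\varepsilon(x)=I-\omega^{-1}W(\omega-K)^{-1}W^* . \tag{1}
$$
For $\xi\in\mathbb R^3\setminus\{0\}$, decomposed along and across the background field, we put
$$
p(x,\xi):=\frac{\xi\cdot\varepsilon(x)\xi}{|\xi|^2}
=\frac{\varepsilon_\perp|\xi_\perp|^2+\varepsilon_\parallel|\xi_\parallel|^2}{|\xi|^2},
$$
where
$$
\varepsilon_\perp=1-\sum_\alpha\frac{\Omega_\alpha^2}{\omega^2-|b_\alpha|^2},\qquad
\varepsilon_\parallel=1-\sum_\alpha\frac{\Omega_\alpha^2}{\omega^2}.
$$
The frequency $\omega$ is called **resonant** if $\Sigma_\omega:=\{p=0\}$ is not empty. It is called **regular** if there is a smooth real function $g(x,\xi)$, $\xi\ne0$, positively homogeneous of degree one in $\xi$, such that
$$
\{g,p\}:=\partial_\xi g\cdot\partial_xp-\partial_xg\cdot\partial_\xi p>0\quad\text{on }\Sigma_\omega . \tag{2}
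$$
The set $\Sigma_\omega\cap\{|\xi|=1\}$ is compact, and the regular frequencies form an open set $\sigma_{\rm reg}\subset(0,\infty)\setminus\sigma_{\rm cyc}$. Negative frequencies need no separate study, because complex conjugation anticommutes with $\mathbb A$.

### 2.2. Statement of the main results

#### 2.2.1. The limiting absorption principle

For $1/2<s\le1$, sources are taken in
$$
\mathcal X_s:=\{U:\ \langle x\rangle^sU\in H^s(\mathbb R^3)\},\qquad \langle x\rangle=(1+|x|^2)^{1/2},
$$
and solutions in the dual space $\mathcal X_s^*\supset\mathcal H$. For $\nu\ge0$ and $\operatorname{Im}\zeta>0$, we set
$$
R_\nu(\zeta):=(\mathbb A-i\nu\Pi-\zeta)^{-1}.
$$

**Theorem 1 (Limiting absorption).**

(i) The eigenvalues of $\mathbb A$ in $\sigma_{\rm reg}$ have finite multiplicity and no accumulation point in $\sigma_{\rm reg}$.

(ii) Let $\omega\in\sigma_{\rm reg}\setminus\sigma_{\rm pt}$. For some $\delta>0$, the map $(\zeta,\nu)\mapsto R_\nu(\zeta)\in\mathcal L(\mathcal X_s,\mathcal X_s^*)$ extends to
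$$
|\operatorname{Re}\zeta-\omega|\le\delta,\qquad 0\le\operatorname{Im}\zeta\le\delta,\qquad 0\le\nu\le\delta
$$
as a Hölder continuous map of exponent $\gamma=(2s-1)/(2s+1)$. In particular, the following limits exist in operator norm and agree:
$$
R^+(\omega):=\lim_{\eta\searrow0}R_0(\omega+i\eta)=\lim_{\nu\searrow0}R_\nu(\omega).
$$

Condition (2) can be checked for a large class of plasmas.

**Theorem 2 (Star-shaped plasmas).** Assume that the background field is uniform and that $\Omega_\alpha^2=\theta_\alpha n(x)$, with constants $\theta_\alpha>0$ and
$$
x\cdot\nabla n(x)<0\quad\text{whenever }x\ne0\text{ and }n(x)>0 .
$$

(i) Every $\omega>0$ is regular, except possibly the $|b_\alpha|$ and the finitely many frequencies for which $\varepsilon_\perp(0)\,\varepsilon_\parallel(0)=0$.

(ii) $\mathbb A$ has no singular continuous spectrum, and no eigenvalue larger than $\max_\alpha|b_\alpha|$.

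(iii) Every source $(j,0,0)$ with $j\in C_c^\infty(\{|x|>\rho_0\})$ and $\operatorname{div}j=0$ belongs to $\mathcal H_{\rm ac}$.

For one species with peak plasma frequency $\Omega_{\max}$, Theorem 1 (ii) thus applies on the whole upper hybrid band $|b|<\omega<(|b|^2+\Omega_{\max}^2)^{1/2}$, except possibly at $\omega=\Omega_{\max}$.

**Remark.** Without magnetic field, no hypothesis on the shape is needed. Put $\Omega^2=\sum_\alpha\Omega_\alpha^2$ and $g=-\xi\cdot\nabla\Omega^2$. Then $\{g,p\}=\omega^{-2}|\nabla\Omega^2|^2$, so $\omega$ is regular whenever $\omega^2$ is a regular value of $\Omega^2$. By compactness, the same $g$ works at this frequency for every non-uniform background field which is small enough in $C^1$.

#### 2.2.2. The limiting amplitude principle and the heating

Let $U(t)$ solve the collisionless problem
$$
U'+i\mathbb AU=G\,e^{-i\omega t},\qquad U(0)=0 . \tag{3}
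$$

**Theorem 3 (Limiting amplitude).** If $\omega\in\sigma_{\rm reg}\setminus\sigma_{\rm pt}$ and $G\in\mathcal X_s\cap\mathcal H_{\rm ac}$, then
$$
\lim_{t\to+\infty}\big\|U(t)+i\,e^{-i\omega t}R^+(\omega)G\big\|_{\mathcal X_s^*}=0 .
$$

**Theorem 4 (Resonant heating).** Let $\omega\in\sigma_{\rm reg}\setminus\sigma_{\rm pt}$.

(i) The limit
$$
Q_\omega(G):=\lim_{\nu\searrow0}2\nu\,\|\Pi R_\nu(\omega)G\|^2
$$
exists for all $G\in\mathcal X_s$ and defines a bounded quadratic form. If $Q_\omega(G)>0$, then $R^+(\omega)G\notin L^2_{\rm loc}$.

(ii) If moreover $G\in\mathcal H_{\rm ac}$, then for every $\rho>\rho_0$,
$$
\lim_{t\to+\infty}\frac1t\int_{|x|<\rho}|U(t)|^2\,dx=Q_\omega(G).
$$

(iii) The form $Q_\omega$ is non-zero if and only if $\omega$ is resonant.

At a resonant frequency, the sources which do not heat therefore form a proper closed subspace. For the other sources of $\mathcal H_{\rm ac}$, the amplitude converges as a distribution while the local energy grows like $t$. This differs from the interface resonance of [4], which comes from an eigenvalue and makes the energy grow like $t^2$.

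#### 2.2.3. A plasma for which the principle fails

Let $(r,\phi,z)$ be cylindrical coordinates. Consider one species with $\Omega=\Omega(r,z)\not\equiv0$ supported away from the axis, and with $b=\beta e_\phi$ on $\operatorname{supp}\Omega$, where $\beta>0$. We extend $b$ as $\beta(\cos\vartheta\,e_z+\sin\vartheta\,e_\phi)$, where $\vartheta(r,z)$ is smooth, has compact support in $\{r>0\}$ and equals $\pi/2$ on $\operatorname{supp}\Omega$.

**Theorem 5.** For this plasma, for every non-empty open interval $I\subset(0,\min(\beta,\max\Omega))$ and every $s>0$, however large,
$$
\sup_{\lambda\in I,\ 0<\eta<1}\|R_0(\lambda+i\eta)\|_{\mathcal L(\mathcal X_s,\mathcal X_s^*)}=+\infty .
$$

### 2.3. Recap of three standard tools

We write $\lesssim$ for inequalities up to a constant independent of the varying parameters, and $\mathcal S$ for the Schwartz space.

**Pseudodifferential operators** [14, Ch. XVIII]. Let $\operatorname{Op}$ be the Weyl quantization. Let $\Psi^m$ be the class of operators whose scalar or matrix symbols satisfy
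$$
|\partial_x^\mu\partial_\xi^{\mu'}f|\le C_{\mu\mu' l}\,\langle x\rangle^{-l}\langle\xi\rangle^{m-|\mu'|}\quad\text{for all }\mu,\mu',l .
$$
These operators preserve $\mathcal S$. They map $H^r$ boundedly to $H^{r-m}$ and compactly to $H^{r'}$ for $r'<r-m$. They can be composed with each other, with polynomials and with Fourier multipliers having smooth symbols, and principal symbols multiply. If one factor is scalar, a commutator gains one order, and $i[\operatorname{Op}f,\operatorname{Op}h]$ has principal symbol $\{f,h\}$.

**Commutators** [2, §5.1, §6.2, Prop. 7.2.10]. For a selfadjoint $D$, let $C^1(D)$ be the algebra of bounded operators $X$ which preserve $\operatorname{Dom}D$ and have a bounded commutator with $D$. If such an $X$ is invertible, then $X^{-1}\in C^1(D)$ and $[X^{-1},D]=-X^{-1}[X,D]X^{-1}$. If the resolvent of $\mathbb A$ belongs to $C^1(D)$, then the form $[\mathbb A,D]$ vanishes on each eigenvector of $\mathbb A$ (virial theorem).

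**Interior regularity.** Let $u=(E,H)$ be a distribution such that $(\mathbb A_0-\zeta)u=f$ in a bounded open set $O$, with $\zeta$ in a compact subset of $\mathbb C\setminus\{0\}$. Then
$$
(-\Delta-\zeta^2)u=(\mathbb A_0+\zeta)f+\zeta^{-1}\nabla\operatorname{div}f .
$$
Hence, for $O'\Subset O$ and every $m$,
$$
\|u\|_{L^2(O')}\lesssim\|f\|_{L^2(O)}+\|u\|_{H^{-m}(O)} . \tag{4}
$$
If $f=0$, the left-hand side can be replaced by any Sobolev norm on $O'$.

## 3. The spectral density

### 3.1. Motivation and main result

A wave can leave a bounded region of phase space in two ways: it radiates to $|x|=\infty$, or it stays in the plasma while $|\xi|\to\infty$. We construct one selfadjoint operator $D$ which increases along both motions.

Fix $\omega\in\sigma_{\rm reg}$ and $g$ as in (2). Since $p$ is even in $\xi$, the function $-g(x,-\xi)$ also satisfies (2). After averaging and using a cutoff in $x$, we may assume that
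$$
g\text{ is odd in }\xi,\qquad g=x\cdot\xi+g_1,\qquad g_1=0\text{ for large }|x| .
$$
Let $\kappa(\xi)$ be smooth and real, equal to $0$ near $0$ and to $1$ for $|\xi|\ge1$. Let $P_{\rm lo}$ be the Fourier multiplier $\xi\xi^\top/|\xi|^2$, and $P_{\rm tr}=I-P_{\rm lo}$. We define
$$
D_0=-i\big(x\cdot\nabla+\tfrac32\big),\qquad T=\kappa(-i\nabla)\operatorname{Op}(\kappa g_1)\,\kappa(-i\nabla),
$$
$$
D_{\rm f}=D_0+P_{\rm lo}TP_{\rm lo}+P_{\rm tr}TP_{\rm tr},\qquad D=\operatorname{diag}(D_{\rm f},\,D_{\rm f},\,D_0+T).
$$
The projections are needed because $\mathbb A$ controls no derivative of the longitudinal fields. We shall see that $D$ is selfadjoint. We set $\mathcal D^s=\operatorname{Dom}\langle D\rangle^s$ and denote its dual by $\mathcal D^{-s}$.

**Proposition 6.** Let $\omega\in\sigma_{\rm reg}\setminus\sigma_{\rm pt}$. There is $\delta>0$ such that, uniformly for $|\operatorname{Re}\zeta-\omega|\le\delta$, $0<\operatorname{Im}\zeta\le\delta$, $0\le\nu\le\delta$ and $a\in\mathbb R$,
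$$
\|\langle D-a\rangle^{-s}R_\nu(\zeta)\langle D-a\rangle^{-s}\|\lesssim1, \tag{5}
$$
$$
\|\langle D-a\rangle^{-2}R_\nu(\zeta)\mathbf 1_{D\ge a}\|+\|\mathbf 1_{D<a}R_\nu(\zeta)\langle D-a\rangle^{-2}\|\lesssim1 . \tag{6}
$$
On the same set, $(\zeta,\nu)\mapsto R_\nu(\zeta)\in\mathcal L(\mathcal D^s,\mathcal D^{-s})$ is uniformly Hölder continuous of exponent $\gamma$.

Thus $R^+(\lambda)$ exists for $|\lambda-\omega|\le\delta$ and inherits (5) and (6). Stone's formula gives the following.

**Corollary 7.** The spectral density $\mathbb M_\lambda:=(2\pi i)^{-1}\big(R^+(\lambda)-R^+(\lambda)^*\big)$ is Hölder continuous near $\omega$ with values in $\mathcal L(\mathcal D^s,\mathcal D^{-s})$. For bounded Borel functions $f$ supported near $\omega$, one has $f(\mathbb A)=\int f(\lambda)\,\mathbb M_\lambda\,d\lambda$.

### 3.2. Properties of the conjugate operator

Let $\mathbb P=\operatorname{diag}(P_{\rm tr},P_{\rm tr},0)$. Then $\mathbb A_0=\mathbb P\mathbb A_0\mathbb P$ and
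$$
\|\mathbb PU\|_{H^1}\lesssim\|U\|_{\mathbb A}:=\|U\|+\|\mathbb AU\| . \tag{7}
$$
The next lemma does not use (2), so it also applies to $D=D_0$.

**Lemma 8.**

(a) $D$ is essentially selfadjoint on $\mathcal S$ and commutes with $\Pi$ and $\mathbb P$.

(b) $[\Psi^m,D]\subset\Psi^m$, and $[M,D]\in\Psi^0$ for every smooth matrix $M(x)$ which is constant outside a compact set.

(c) For some $Z\in\Psi^1$,
$$
C:=i[\mathbb A,D]=\mathbb A_0+\mathbb PZ\mathbb P+i[\mathbb B,D]. \tag{8}
$$
Both $C$ and $[C,D]$ extend to bounded operators from $\operatorname{Dom}\mathbb A$ to $\mathcal H$.

(d) If $L=\mathbb A-i\nu\Pi-\zeta-i\tau C$ is bijective from $\operatorname{Dom}\mathbb A$ to $\mathcal H$, then $L^{-1}\in C^1(D)$ and $[L^{-1},D]=-L^{-1}[L,D]L^{-1}$.

*Proof.* The symbols $\kappa P_{\rm lo}$ and $\kappa P_{\rm tr}$ are smooth. Hence $D$ differs from the scalar operator $D_0+T$ by an element of $\Psi^0$, which gives (b).

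With $\mathcal N=1-\Delta+|x|^2$, we have $\|DU\|\lesssim\|\mathcal NU\|$ and $|\langle[D,\mathcal N]U,U\rangle|\lesssim\langle\mathcal NU,U\rangle$ on $\mathcal S$. By Nelson's commutator theorem [24, Thm. X.37], these bounds imply essential selfadjointness. The commutation properties hold because dilations commute with $P_{\rm lo}$.

Next, $i[\mathbb A_0,D_0]=\mathbb A_0$. The operator $Z=i[\mathbb A_0,D-D_0]$ belongs to $\Psi^1$ and satisfies $Z=\mathbb PZ\mathbb P$, and the same is true of $[Z,D]$. Together with (b) and (7), this proves (c).

For (d), the multiplier $r_0=(\mathbb A_0-i)^{-1}$ preserves $\mathcal S$, and so does the bounded invertible operator $X=Lr_0$. On $\mathcal S$,
$$
[r_0,D]=-r_0[\mathbb A_0,D]r_0,\qquad [X,D]=[L,D]r_0-X[\mathbb A_0,D]r_0 .
$$
These operators are bounded, so $r_0$ and $X$ belong to $C^1(D)$. It remains to expand the commutator of $L^{-1}=r_0X^{-1}$ with $D$. ∎

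### 3.3. Positivity of the commutator

Let $\Gamma U:=\big(0,0,\,J-(\omega-K)^{-1}W^*E\big)$. Multiplying out the blocks and using (1), one finds
$$
\mathbb B=\operatorname{diag}\big(\omega(I-\varepsilon),0,0\big)+\omega\Pi+\Gamma^*(K-\omega)\Gamma . \tag{9}
$$
This identity relates the Hamiltonian to the scalar symbol $p$.

**Lemma 9.** Let $U_j\in\operatorname{Dom}\mathbb A$ satisfy $\|U_j\|=1$, $U_j\rightharpoonup0$ and $(\mathbb A-\omega)U_j\to0$. Then $\liminf\langle CU_j,U_j\rangle>0$.

*Proof.* We drop the index $j$ and put $e=P_{\rm lo}E$.

*Step 1: the transverse part.* By (7), $\mathbb PU\rightharpoonup0$ in $H^1$. Hence every operator of $\Psi^0$ sends $\mathbb PU$ to a sequence which tends to $0$ in $L^2$, and $\langle Z\mathbb PU,\mathbb PU\rangle\to0$. In particular $\mathbb B\mathbb PU=(0,0,W^*P_{\rm tr}E)\to0$. Therefore
$$
\langle(\mathbb A_0+\mathbb PZ\mathbb P)U,U\rangle=\langle(\omega-\mathbb B)U,\mathbb PU\rangle+o(1)=\omega\|\mathbb PU\|^2+o(1). \tag{10}
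$$

*Step 2: reduction to $e$.* The third row of $(\mathbb A-\omega)U\to0$ gives $\Gamma U\to0$. The longitudinal parts of the other two rows then give $P_{\rm lo}H\to0$ and $P_{\rm lo}\varepsilon E\to0$. As $\varepsilon-I$ and $W^*$ belong to $\Psi^0$, Step 1 yields
$$
P_{\rm lo}\varepsilon e\to0,\qquad 1\lesssim\|\mathbb PU\|^2+\|e\|^2+o(1). \tag{11}
$$
When the commutator of $\Gamma^*(K-\omega)\Gamma$ with $D$ is expanded, each term is a product of bounded operators with $\Gamma$ on the right or $\Gamma^*$ on the left. Since $[\varepsilon,D_{\rm f}]\in\Psi^0$, identity (9) gives
$$
\langle i[\mathbb B,D]U,U\rangle=-\omega\langle i[\varepsilon,D_{\rm f}]e,e\rangle+o(1). \tag{12}
$$

*Step 3: the scalar symbol.* Let $q=\operatorname{Op}(\kappa(p-1))$. At the level of symbols, $P_{\rm lo}(\xi)\varepsilon(x)P_{\rm lo}(\xi)=p(x,\xi)P_{\rm lo}(\xi)$. Low frequencies only contribute an element of $\Psi^{-\infty}$ between the projections, so
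$$
P_{\rm lo}(\varepsilon-I)P_{\rm lo}=P_{\rm lo}(q+Z')P_{\rm lo}\quad\text{with }Z'\in\Psi^{-1}.
$$
The commutator $[q,P_{\rm lo}]$ is compact and $e\rightharpoonup0$, so (11) implies $(1+q)e\to0$. Since $D_{\rm f}$ commutes with $P_{\rm lo}$, we may replace $\varepsilon$ by $q+Z'$ in (12). As $q$ is scalar, this gives
$$
-\langle i[\varepsilon,D_{\rm f}]e,e\rangle=\langle\operatorname{Op}(\kappa\{g,p\})e,e\rangle+o(1). \tag{13}
$$

By (2) and compactness, there are $\Lambda,c>0$ such that $\{g,p\}+\Lambda p^2\ge2c$ everywhere. The function $(\{g,p\}+\Lambda p^2-c)^{1/2}$ is smooth, homogeneous of degree zero, and constant for large $|x|$. Quantizing it shows that
$$
\operatorname{Op}(\kappa\{g,p\})+\Lambda(1+q)^2-c
$$
is a non-negative operator plus a compact one. Hence (13) is at least $c\|e\|^2-o(1)$. From (8), (10) and (12) we obtain
$$
\langle CU,U\rangle\ge\omega\|\mathbb PU\|^2+\omega c\|e\|^2-o(1),
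$$
and (11) concludes the proof. ∎

**Corollary 10.** If $\omega\notin\sigma_{\rm pt}$, there are $c,\Lambda>0$ such that, for $\lambda$ close to $\omega$ and all $U\in\operatorname{Dom}\mathbb A$,
$$
\langle CU,U\rangle\ge c\|U\|^2-\Lambda\|(\mathbb A-\lambda)U\|^2 . \tag{14}
$$

*Proof.* It suffices to treat $\lambda=\omega$. If the claim fails, there are unit vectors $U_j$ with
$$
\langle CU_j,U_j\rangle+j\|(\mathbb A-\omega)U_j\|^2\le1/j .
$$
Since $C$ is $\mathbb A$-bounded, $(\mathbb A-\omega)U_j\to0$. Every weak limit point lies in $\ker(\mathbb A-\omega)=\{0\}$, so $U_j\rightharpoonup0$. This contradicts Lemma 9. ∎

### 3.4. Proof of Proposition 6

We follow [19, 20, 22, 15]. We give the details because uniformity in $\nu$ and $a$ is needed in §5. Write $\zeta=\lambda+i\eta$ and $D_a=D-a$.

*Step 1: a regularized resolvent.* For $0\le\tau\le\delta$, let $L_\tau=\mathbb A-i\nu\Pi-\zeta-i\tau C$ and $F=L_\tau U$. If $\delta$ is small, Lemma 8 (c) gives $\|(\mathbb A-\lambda)U\|\lesssim\|F\|+\delta\|U\|$. We also have
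$$
-\operatorname{Im}\langle F,U\rangle=\eta\|U\|^2+\nu\|\Pi U\|^2+\tau\langle CU,U\rangle .
$$
Using (14) and decreasing $\delta$, we obtain
$$
(\eta+\tau)\|U\|_{\mathbb A}^2\lesssim|\langle F,U\rangle|+\|F\|^2 .
$$
Since $L_0$ is bijective, the method of continuity shows that $\mathcal G:=L_\tau^{-1}$ exists. The same argument applies to the formal adjoint. For every selfadjoint $w$ with $\|w\|\le1$, it follows that
$$
\|\mathcal G\|\lesssim\tau^{-1},\qquad
\|\mathcal Gw\|+\|\mathcal G^*w\|\lesssim\tau^{-1/2}\big(1+\|w\mathcal Gw\|\big)^{1/2}, \tag{15}
$$
where the norms on the left may be taken from $\mathcal H$ to $\operatorname{Dom}\mathbb A$. By Lemma 8 (d) and $[\Pi,D]=0$,
$$
\partial_\tau\mathcal G=i\mathcal GC\mathcal G=[\mathcal G,D_a]-i\tau\,\mathcal G[C,D]\mathcal G . \tag{16}
$$

*Step 2: proof of (5).* Take $w=\langle D_a\rangle^{-s}\langle\tau D_a\rangle^{s-1}$, which satisfies $\|D_aw\|+\|\partial_\tau w\|\lesssim\tau^{s-1}$. For $\Phi_\tau=w\mathcal Gw$, (15) and (16) give
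$$
\|\partial_\tau\Phi_\tau\|\lesssim\tau^{s-3/2}\big(1+\|\Phi_\tau\|\big)^{1/2}+1+\|\Phi_\tau\| .
$$
Since $s>1/2$, Gronwall's lemma started at $\tau=\delta$ yields $\|\Phi_\tau\|\lesssim1$, and then $\|\Phi_\tau-\Phi_0\|\lesssim\tau^{s-1/2}$. This proves (5).

*Step 3: Hölder continuity.* By (15), both $\partial_\zeta\Phi_\tau=w\mathcal G^2w$ and $\partial_\nu\Phi_\tau=iw\mathcal G\Pi\mathcal Gw$ are $O(\tau^{-1})$. At two points $(\zeta,\nu)$ at a small distance $d$, the values of $\Phi_0$ thus differ by $O(\tau^{s-1/2}+d/\tau)$. Choosing $\tau=d^{2/(2s+1)}$ gives $O(d^\gamma)$.

*Step 4: proof of (6).* Step 2 with $s=1$ and (15) give
$$
\|\langle D_a\rangle^{-1}\mathcal G\|+\|\mathcal G\langle D_a\rangle^{-1}\|\lesssim\tau^{-1/2}.
$$
By (16), the $\tau$-derivative of $\langle D_a\rangle^{-2}\mathcal G\,e^{-\tau D_a}\mathbf 1_{D\ge a}$ equals
$$
-\langle D_a\rangle^{-2}\big(D_a\mathcal G+i\tau\,\mathcal G[C,D]\mathcal G\big)e^{-\tau D_a}\mathbf 1_{D\ge a}=O(\tau^{-1/2}).
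$$
Integration over $(0,\delta)$ bounds the first term of (6). For the second, we differentiate $\mathbf 1_{D<a}e^{\tau D_a}\mathcal G\langle D_a\rangle^{-2}$ in the same way. ∎

## 4. The two limiting principles

### 4.1. Proof of Theorem 1

If (i) failed, there would be an orthonormal sequence of eigenvectors $U_j$ whose eigenvalues tend to some $\omega\in\sigma_{\rm reg}$. By Lemma 8 (d) and the virial theorem, $\langle CU_j,U_j\rangle=0$. This contradicts Lemma 9.

The embedding $\mathcal X_1\subset\mathcal D^1$ is continuous, hence so is $\mathcal X_s\subset\mathcal D^s$ by complex interpolation. Part (ii) therefore follows from Proposition 6. ∎

### 4.2. Proof of Theorem 2

(i) Here $p=1-n(x)m(\xi)$, with $m$ homogeneous of degree zero. On $\Sigma_\omega$ we have $n>0$ and $m=1/n$, so
$$
\{x\cdot\xi,p\}=x\cdot\partial_xp=-\frac{x\cdot\nabla n}{n}.
$$
This is positive except at $x=0$, whatever the signs of $\varepsilon_\perp$ and $\varepsilon_\parallel$.

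To treat the origin, set $\tilde g=-|\xi|^2\,x\cdot\partial_\xi p(0,\xi)$. Then
$$
\{\tilde g,p\}(0,\xi)=|\xi|^2\,|\partial_\xi p(0,\xi)|^2 .
$$
If $\varepsilon_\perp(0)\varepsilon_\parallel(0)\ne0$, the quadratic form $|\xi|^2p(0,\xi)$ is non-degenerate, so this bracket is positive wherever $p(0,\xi)=0$. By compactness, $g=x\cdot\xi+c\,\tilde g$ satisfies (2) for small $c>0$. The excluded set is finite because $\varepsilon_\perp(0)\varepsilon_\parallel(0)$ is a non-zero rational function of $\omega$.

(ii) By (i) and Corollary 7, the singular spectral measure is carried by a countable set, so it has no continuous part.

Let $\mathbb AU=\omega U$ with $\omega>\max_\alpha|b_\alpha|$. Then $\Gamma U=0$ and $-i\operatorname{curl}E=\omega H$. The virial theorem for $D_0$ and (9) give
$$
0=\langle\mathbb A_0U,U\rangle+\omega\langle(x\cdot\nabla\varepsilon)E,E\rangle
=2\omega\|H\|^2+\sum_\alpha\theta_\alpha\big\langle(-x\cdot\nabla n)(\omega-K_\alpha)^{-1}E,E\big\rangle .
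$$
The matrices $\omega-K_\alpha$ are positive definite. Hence $H=0$, and $E=0$ almost everywhere on $\{n>0\}$. Then $\Gamma U=0$ gives $J=0$, and the first row of $\mathbb AU=\omega U$ gives $E=0$.

(iii) By (ii), it suffices to show that $(j,0,0)$ is orthogonal to all eigenvectors. For an eigenvalue $\lambda\ne0$, the field $E$ is an $L^2$ solution of $(\Delta+\lambda^2)E=0$ in $\{|x|>\rho_0\}$, and it vanishes there by Rellich's lemma. For $\lambda=0$, we have $\operatorname{curl}E=0$ in $\mathbb R^3$, so $E$ is orthogonal to the divergence-free field $j$. ∎

### 4.3. Proof of Theorem 3

We follow the scheme of [4, §4.2]. Duhamel's formula reads
$$
e^{i\omega t}U(t)=i\,\frac{e^{-it(\mathbb A-\omega)}-1}{\mathbb A-\omega}\,G . \tag{17}
$$
Let $I$ be a small interval centered at $\omega$. By Corollary 7,
$$
\mathbf 1_I(\mathbb A)e^{i\omega t}U(t)
=\Big(\int_I\frac{\sin t(\lambda-\omega)}{\lambda-\omega}\,d\lambda\Big)\mathbb M_\omega G
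+i\int_I\big(e^{-it(\lambda-\omega)}-1\big)\frac{\mathbb M_\lambda-\mathbb M_\omega}{\lambda-\omega}\,G\,d\lambda .
$$
Hölder continuity makes the last quotient integrable in $\mathcal X_s^*$. By the Riemann–Lebesgue lemma, the expression tends to
$$
-i\Big(i\pi\mathbb M_\omega G+\int_I\frac{\mathbb M_\lambda-\mathbb M_\omega}{\lambda-\omega}\,G\,d\lambda\Big)
=-i\lim_{\eta\searrow0}R_0(\omega+i\eta)\mathbf 1_I(\mathbb A)G .
$$

The remaining part of (17) is $ie^{-it(\mathbb A-\omega)}G'-iG'$, where $G'=(\mathbb A-\omega)^{-1}\mathbf 1_{\mathbb R\setminus I}(\mathbb A)G\in\mathcal H_{\rm ac}$. Its first term tends to $0$ weakly in $\mathcal H$. It therefore tends to $0$ in $\mathcal X_s^*$, into which $\mathcal H$ embeds compactly. The two limits add up to $-iR^+(\omega)G$. ∎

## 5. Resonant heating

This section proves Theorem 4. We write $R^+=R^+(\omega)$.

### 5.1. The local energy balance

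Let $\chi\in C_c^\infty(\mathbb R^3;[0,1])$ be radial and equal to $1$ near $\{|x|\le\rho_0\}$. By Lemma 8 (b) and interpolation, $\chi$ acts boundedly on $\mathcal D^s$. The operator $\Theta:=i[\mathbb A,\chi]$ is multiplication by a Hermitian matrix. It acts only on the field part, and it is supported in the vacuum shell $\mathcal V:=\operatorname{supp}\nabla\chi$.

Suppose that $U_1,U_2\in L^2_{\rm loc}$ solve $(\mathbb A-i\nu\Pi-\lambda-i\eta)U_l=G_l\in\mathcal H$. Their fields are locally in $H(\operatorname{curl})$, and integration by parts gives
$$
2\langle\chi(\nu\Pi+\eta)U_1,U_2\rangle=-i\big(\langle U_1,\chi G_2\rangle-\langle\chi G_1,U_2\rangle\big)+\langle\Theta U_1,U_2\rangle . \tag{18}
$$

*Proof of (i).* Let $G\in\mathcal D^s$ and $\nu>0$. By (5),
$$
\nu\|\Pi R_\nu(\zeta)G\|^2\le\operatorname{Im}\langle R_\nu(\zeta)G,G\rangle\lesssim\|G\|_{\mathcal D^s}^2 .
$$
The bound on the left-hand side persists for $U_\nu=R_\nu(\omega)G$. The currents of $U_\nu$ are thus in $L^2$, and (4) shows that $U_\nu\in L^2_{\rm loc}$. So (18) applies with $\eta=0$.

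As $\nu\to0$, we have $U_\nu\to R^+G$ in $\mathcal D^{-s}$. By (4), the fields also converge in $L^2(\mathcal V)$. In $\{|x|>\rho_0\}$, the currents are obtained by applying $(K-\omega-i\nu)^{-1}$ to those of $G$, so they remain bounded in $L^2$. The cutoff on the left of (18) can therefore be removed in the limit.

It follows that $Q_\omega$ exists and is bounded on $\mathcal D^s$, with polarization
$$
Q_\omega(G_1,G_2)=-i\big(\langle R^+G_1,\chi G_2\rangle-\langle\chi G_1,R^+G_2\rangle\big)+\langle\Theta R^+G_1,R^+G_2\rangle . \tag{19}
$$
If $R^+G\in L^2_{\rm loc}$, then (18) with $\nu=\eta=0$ gives $Q_\omega(G)=0$.

*Proof of (ii).* We first claim that the fields of $e^{-it\mathbb A}G$ tend to $0$ in $L^2_{\rm loc}(\{|x|>\rho_0\})$ for every $G\in\mathcal H_{\rm ac}$. By density, we may take $G=\mathbb AG'$ with $G'\in\operatorname{Dom}\mathbb A^2\cap\mathcal H_{\rm ac}$. Outside the plasma, the fields are then divergence-free, and they and their curls are bounded in $L^2$. They are thus bounded in $H^1_{\rm loc}$ and tend weakly to $0$, which proves the claim.

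By (17),
$$
(\mathbb A-\omega)\big(e^{i\omega t}U(t)+iR^+G\big)=ie^{i\omega t}e^{-it\mathbb A}G .
$$
The claim, Theorem 3 and (4) show that the fields of $e^{i\omega t}U(t)$ converge to those of $-iR^+G$ in $L^2(\mathcal V)$. Hence
$$
\frac d{dt}\langle\chi U,U\rangle=2\operatorname{Re}\langle\chi G,e^{i\omega t}U\rangle+\langle\Theta U,U\rangle\longrightarrow Q_\omega(G)
$$
by (19). We integrate in time and enclose $\mathbf 1_{|x|<\rho}$ between two admissible cutoffs $\chi$.

### 5.2. Non-resonant frequencies

Assume that $\Sigma_\omega=\varnothing$. The fields of $R^+G$ belong to $H^{-1}_{\rm loc}$ and satisfy
$$
i\operatorname{curl}H-\omega\varepsilon E\in L^2,\qquad i\operatorname{curl}E+\omega H\in L^2 .
$$
So $\operatorname{curl}E$, $\operatorname{div}(\varepsilon E)$, $\operatorname{curl}H$ and $\operatorname{div}H$ belong to $H^{-1}_{\rm loc}$. This first-order system has an injective principal symbol, because $p$ does not vanish. Elliptic regularity gives $E,H\in L^2_{\rm loc}$, and then $J\in L^2_{\rm loc}$. By (i), $Q_\omega=0$.

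### 5.3. Resonant frequencies

Assume that $\Sigma_\omega\ne\varnothing$ and, for a contradiction, that $Q_\omega=0$ on $\mathcal X_s$. Since $\mathcal S$ is a core for $D$, the form (19) then vanishes on $\mathcal D^1$.

*Step 1: an approximate solution.* The Hamiltonian flow of $p$ preserves $\Sigma_\omega$, and $g$ is strictly monotone along it. So $g$ does not vanish identically on $\Sigma_\omega$. Since $g$ is odd, there is $(x_0,\xi_0)\in\Sigma_\omega$ with $|\xi_0|=1$ and $g(x_0,\xi_0)>0$.

Call *packet* a family of the form
$$
k^{3/4}f_k\big(k^{1/2}(x-x_0)\big)e^{ikx\cdot\xi_0},\qquad k\to+\infty,
$$
with $f_k$ bounded in $\mathcal S$. Put $a_k=k\,g(x_0,\xi_0)$. Taylor expansion of the symbol of $D$ at $(x_0,k\xi_0)$ shows that $k^{-1/2}(D-a_k)$ maps packets to packets.

Let $\varphi$ be a scalar packet with a fixed non-zero profile in $C_c^\infty$, and let $v=\omega\varepsilon(x_0)\xi_0$. Since $\xi_0\cdot v=0$, we have $-\xi_0\times(\xi_0\times v)=v$. Define $Y=(E,H,J)$ by
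$$
E=(ik)^{-1}\nabla\varphi,\qquad H=k^{-1}(\xi_0\times v)\,\varphi,\qquad J=(\omega-K)^{-1}W^*E .
$$
The leading terms cancel in
$$
F:=(\mathbb A-\omega)Y=(i\operatorname{curl}H-\omega\varepsilon E,\,-\omega H,\,0),
$$
so $k^{1/2}F$ is a packet. Therefore
$$
\|Y\|\gtrsim1,\qquad\|(D-a_k)Y\|\lesssim k^{1/2},\qquad\|F\|\lesssim k^{-1/2},\qquad\|(D-a_k)^2F\|\lesssim k^{1/2}. \tag{20}
$$
For large $k$ we have $\chi Y=Y$. Moreover $R^+F=Y$, as one sees by letting $\eta\to0$ in $R_0(\omega+i\eta)F=Y+i\eta R_0(\omega+i\eta)Y$.

*Step 2: a lower bound.* By (20), half of the spectral mass of $Y$ for $D$ lies within $O(k^{1/2})$ of $a_k$. Divide this range into unit intervals. For large $k$, we find $a>0$ and a unit vector $V=\mathbf 1_{[a,a+1)}(D)V$ such that
$$
|\langle Y,V\rangle|\gtrsim k^{-1/4}. \tag{21}
$$

*Step 3: an upper bound.* Let $F_+=\mathbf 1_{D\ge a}F$ and $F_-=\mathbf 1_{D<a}F$. From $Y=\chi R^+F$ and $Q_\omega(F_-,V)=0$, we get
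$$
\langle Y,V\rangle=\langle R^+F_+,\chi V\rangle+\langle\chi F_-,R^+V\rangle-i\langle\Theta R^+F_-,R^+V\rangle . \tag{22}
$$
We show that each term is $O(k^{-1/2})$.

*First term.* The iterated commutators of $\chi$ with $D$ are bounded, so $\|\langle D_a\rangle^2\chi V\|\lesssim1$. By (6), this term is $O(\|F\|)$.

*Second term.* For $d>0$ and $X\in C^1(D)$, we have
$$
\mathbf 1_{D\ge a+d}X\mathbf 1_{D<a}=\int_0^\infty e^{-\tau D_a}\mathbf 1_{D\ge a+d}[D,X]\mathbf 1_{D<a}e^{\tau D_a}\,d\tau .
$$
Applying this twice gives $\|\mathbf 1_{D\ge a+d}\,\chi\,\mathbf 1_{D<a}\|\lesssim d^{-2}$. A dyadic sum over $d$ then yields $\|\langle D_a\rangle\mathbf 1_{D\ge a}\chi F_-\|\lesssim\|F\|$. We use (5) with $s=1$ for $\mathbf 1_{D\ge a}\chi F_-$, and the second bound in (6) for $\mathbf 1_{D<a}\chi F_-$. The second term is thus $O(\|F\|)$.

*Third term.* The norm of $\mathcal D^{-2}$ controls local $H^{-2}$ norms. For $G\in\mathcal D^1$, estimate (4), followed by (5) and (6) with $a=0$, bounds the $L^2(\mathcal V)$ norm of the fields of $R^+G$ by a multiple of
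$$
\|G\|+\|\langle D\rangle^{-2}R^+G\|\lesssim\|G\|+\|\langle D\rangle\mathbf 1_{D<0}G\| .
$$
For $G=V$, this is $O(1)$. For $G=F_-$, it is at most $\|F\|+a_k^{-1}\|(D-a_k)^2F\|$, which is $O(k^{-1/2})$ by (20).

Thus $|\langle Y,V\rangle|\lesssim k^{-1/2}$, which contradicts (21). This completes the proof of Theorem 4. ∎

## 6. The toroidal plasma

We prove Theorem 5. Conservation of angular momentum prevents the wavenumber from tending to infinity, and modes of large angular momentum hardly radiate.

Suppose that the supremum is finite. We may shrink $I$ so that its closure lies in $(0,\min(\beta,\max\Omega))$. Let $\mathcal J$ be the selfadjoint generator of the rotations of vector fields about the axis. It is the sum of $-i\partial_\phi$ and a constant matrix, and it commutes with $\mathbb A$. Take $G\in C_c^\infty(\{|x|<\rho_0\})$ with $\mathcal JG=kG$, where $k\ge1$ is an integer, and put $U=R_0(\lambda+i\eta)G$.

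*Step 1: local bounds for fixed $k$.* Add the equation $\mathcal JE=kE$ to the curl and divergence equations of §5.2, written at the frequency $\lambda+i\eta$. On $\operatorname{supp}\Omega$, the principal symbol of $\mathcal J$ vanishes only when $\xi\perp b$. For such $\xi$ and for $\eta=0$,
$$
p=\varepsilon_\perp=1+\frac{\Omega^2}{\beta^2-\lambda^2}\ge1 .
$$
Outside $\operatorname{supp}\Omega$, we have $p=1$. The enlarged system thus has an injective principal symbol, uniformly for $\lambda\in I$ and small $\eta$. Since $U$ is bounded in $\mathcal X_s^*$ by assumption, it is bounded in $L^2_{\rm loc}$, with a bound depending on $G$. Hence $\eta\langle\chi U,U\rangle\to0$ as $\eta\to0$, uniformly in $\lambda\in I$.

*Step 2: small radiation.* Near the shell $\mathcal V$, the fields $u$ of $U$ solve the homogeneous vacuum equations. For every integer $m$, interior regularity gives, with a constant independent of $k$ and $G$,
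$$
k^m\|u\|_{L^2(\mathcal V)}=\|\mathcal J^mu\|_{L^2(\mathcal V)}\lesssim\|U\|_{\mathcal X_s^*}\lesssim\|G\|_{\mathcal X_s}.
$$
By (18), $2\operatorname{Im}\langle U,G\rangle=2\eta\langle\chi U,U\rangle-\langle\Theta U,U\rangle$. We integrate over $\lambda\in I$ and let $\eta\to0$. Stone's formula gives
$$
\|\mathbf 1_I(\mathbb A)G\|\lesssim k^{-m}\|G\|_{\mathcal X_s}. \tag{23}
$$

*Step 3: a trapped wave.* Choose $\omega\in I$ and $(r_1,z_1)$ with $\Omega(r_1,z_1)=\omega$. For a non-zero $f\in C_c^\infty(\mathbb R^2)$ and large $k$, set
$$
\varphi=k^{1/2}f\big(k^{1/2}(r-r_1),\,k^{1/2}(z-z_1)\big)e^{ik\phi},\qquad E=(ik)^{-1}\nabla\varphi,
$$
and $G=\big(E,\,0,\,(\omega-K)^{-1}W^*E\big)$. Then $\mathcal JG=kG$, $\|G\|\gtrsim1$ and $\|G\|_{\mathcal X_s}\lesssim k^s$.

We have $E=r^{-1}\varphi\,e_\phi+O_{L^2}(k^{-1/2})$. On $\operatorname{supp}\varphi$, we also have $\varepsilon e_\phi=(1-\Omega^2/\omega^2)e_\phi=O(k^{-1/2})$. Therefore
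$$
\|(\mathbb A-\omega)G\|=\omega\|\varepsilon E\|\lesssim k^{-1/2}.
$$
The spectral theorem gives $\|\mathbf 1_I(\mathbb A)G\|\gtrsim1$ for large $k$. This contradicts (23) when $m>s$. ∎

## References

[1] S. Agmon, J. Cruz-Sampedro and I. Herbst, Generalized Fourier transform for Schrödinger operators with potentials of order zero, *J. Funct. Anal.* 167 (1999).

[2] W. O. Amrein, A. Boutet de Monvel and V. Georgescu, *$C_0$-Groups, Commutator Methods and Spectral Theory of N-Body Hamiltonians*, Birkhäuser, 1996.

[3] M. Cassier, C. Hazard and P. Joly, Spectral theory for Maxwell's equations at the interface of a metamaterial. Part I: Generalized Fourier transform, *Comm. Partial Differential Equations* 42 (2017).

[4] M. Cassier, C. Hazard and P. Joly, Spectral theory for Maxwell's equations at the interface of a metamaterial. Part II: Limiting absorption, limiting amplitude principles and interface resonance, arXiv:2110.06579.

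[5] P. Ciarlet Jr. and M. Kachanovska, A mathematical study of a hyperbolic metamaterial in free space, *SIAM J. Math. Anal.* 54 (2022).

[6] P. Ciarlet Jr., M. Kachanovska and É. Peillon, Study of a degenerate non-elliptic equation to model plasma heating, *ESAIM Math. Model. Numer. Anal.* 58 (2024).

[7] Y. Colin de Verdière, Spectral theory of pseudodifferential operators of degree 0 and an application to forced linear waves, *Anal. PDE* 13 (2020).

[8] Y. Colin de Verdière and L. Saint-Raymond, Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0, *Comm. Pure Appl. Math.* 73 (2020).

[9] B. Després, L.-M. Imbert-Gérard and O. Lafitte, Solutions to the cold plasma model at resonances, *J. Éc. polytech. Math.* 4 (2017).

[10] B. Després, L.-M. Imbert-Gérard and R. Weder, Hybrid resonance of Maxwell's equations in slab geometry, *J. Math. Pures Appl.* 101 (2014).

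[11] B. Després and R. Weder, Hybrid resonance and long-time asymptotic of the solution to Maxwell's equations, *Phys. Lett. A* 380 (2016).

[12] S. Dyatlov and M. Zworski, Microlocal analysis of forced waves, *Pure Appl. Anal.* 1 (2019).

[13] D. M. Eidus, The principle of limit amplitude, *Russian Math. Surveys* 24 (1969).

[14] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[15] A. Jensen, É. Mourre and P. Perry, Multiple commutator estimates and resolvent smoothness in quantum scattering theory, *Ann. Inst. H. Poincaré Phys. Théor.* 41 (1984).

[16] M. Kachanovska and D. Machado, contribution on waveguides filled with a hyperbolic medium, in *Waves 2026 Book of Abstracts*, arXiv:2607.19425.

[17] M. Kachanovska and É. Peillon, Limiting absorption principle for a hybrid resonance in a two-dimensional cold plasma, preprint, 2025.

[18] C. S. Morawetz, D. C. Stevens and H. Weitzner, A numerical experiment on a second-order partial differential equation of mixed type, *Comm. Pure Appl. Math.* 44 (1991).

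[19] É. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, *Comm. Math. Phys.* 78 (1981).

[20] É. Mourre, Opérateurs conjugués et propriétés de propagation, *Comm. Math. Phys.* 91 (1983).

[21] A. Nicolopoulos, M. Campos Pinto, B. Després and P. Ciarlet Jr., Degenerate elliptic equations for resonant wave problems, *IMA J. Appl. Math.* 85 (2020).

[22] P. Perry, I. M. Sigal and B. Simon, Spectral analysis of N-body Schrödinger operators, *Ann. of Math.* 114 (1981).

[23] A. D. Piliya and V. I. Fedorov, Singularities of the field of an electromagnetic wave in a cold anisotropic plasma with two-dimensional inhomogeneity, *Sov. Phys. JETP* 33 (1971).

[24] M. Reed and B. Simon, *Methods of Modern Mathematical Physics II*, Academic Press, 1975.

[25] J. Royer, Limiting absorption principle for the dissipative Helmholtz equation, *Comm. Partial Differential Equations* 35 (2010).

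[26] T. H. Stix, *Waves in Plasmas*, American Institute of Physics, 1992.

[27] H. Weitzner, Lower hybrid waves in the cold plasma model, *Comm. Pure Appl. Math.* 38 (1985).
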